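# An integral lattice homology for double branched covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** To every link in $S^3$ we assign a bigraded $\mathbb Z[U]$-module: the compactly supported cohomology of the sublevel sets of an explicit piecewise linear function on the Goeritz lattice of a diagram. This extends Némethi's lattice cohomology from plumbed links to all links. Like real Heegaard Floer homology, it separates knots with the same double branched cover. Its minimax values are correction terms, and give a homomorphism from the smooth concordance group to $\mathbb Z$. No gauge theory or holomorphic curves are used. As an application, we obtain an elementary proof of Donaldson's diagonalization theorem for double covers of $S^4$ branched along a connected surface.

## 1. Introduction

Real Floer theory studies a 3-manifold together with an involution, the main example being the double branched cover $\Sigma_2(L)$ of a link. It has a monopole version, due to Li [Li1], and a Heegaard version, due to Guth and Manolescu [GM]. Miyazawa's exotic projective planes [Mi] show how much information is carried by signs in this setting. This motivated Bonciocat [Bo] to determine when $\widehat{HFR}$ lifts to $\mathbb Z$. The Euler characteristics of the two theories were recently identified with the Alexander polynomial at $\sqrt{-1}$ by Srivastava [Sr] and Li [Li2].

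One would like an integral theory of double branched covers that can be read off from a diagram and still has four-dimensional consequences. For plumbed manifolds, lattice cohomology [OS1, Ne] is such a model. It computes Heegaard Floer homology [Ze], and in suitable cases Seiberg–Witten Floer spectra [DSS], including the real spectra of Montesinos knots [KPT]. But it needs a plumbing tree, and its four-dimensional applications pass through elliptic analysis.

In this paper we remove both restrictions. We show that:

- every link diagram determines a piecewise linear function whose sublevel cohomology is a link invariant over $\mathbb Z$;
- this invariant agrees with lattice cohomology for definite plumbing trees, but in general it is not determined by the manifold $\Sigma_2(L)$;
- the minimax values of the function satisfy a cobordism inequality, which yields concordance invariants and diagonalization theorems.

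Invariance comes down to a star–triangle identity for one function of a real variable (Lemma 3.2).

We do not identify our groups with $\widehat{HFR}$, we make no naturality claims, and we do not obtain the analogue of Miyazawa's formula for roll-spun knots sought in [Bo]. These questions are discussed in §7.

### 1.1. Precise formulation of the main results

**Setup.** Let $D\subset\mathbb R^2$ be a diagram of a link $L$, not necessarily connected. Give it the checkerboard coloring in which the unbounded region is white.

- The *Tait graph* has the set $V$ of white regions as vertices. It has an edge $e=uw$ with a sign $\varepsilon_e=\pm1$ for each crossing.
- The *Goeritz form* on $\Lambda=\mathbb Z^V/\mathbb Z(1,\dots,1)$ is
$$G(\theta,\theta')=\sum_{e=uw}\varepsilon_e(\theta_u-\theta_w)(\theta'_u-\theta'_w),\qquad G(\theta):=G(\theta,\theta).$$
We write $b^\pm$ and $\sigma$ for its inertia indices and signature, and put $\nu=\operatorname{rk}\Lambda-b^+$.
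- Suppose the black surface is connected. By Gordon–Litherland [GL], the double cover $X_D$ of $B^4$ branched along the pushed-in surface has $H_1=0$ and intersection lattice $(\Lambda,G)$. This fixes the convention for $\varepsilon_e$. In particular, $G$ then presents $H_1(\Sigma_2(L))$.
- Let $\bar\Lambda=\Lambda/\ker G$, with dual lattice $\bar\Lambda^*\subset\bar\Lambda\otimes\mathbb Q$. The finite group $T(D)=\bar\Lambda^*/\bar\Lambda$ carries a linking form.
- Let $\mathfrak S(D)$ be the set of characteristic vectors $\kappa\in\bar\Lambda^*$ modulo $2\bar\Lambda$. It is a $T(D)$-torsor via $\kappa\mapsto\kappa+2y$, with conjugation $\kappa\mapsto-\kappa$.

For a knot, $\mathfrak S(D)$ is the usual Goeritz description of $\mathrm{Spin}^c(\Sigma_2(K))$. It has odd order, and so has a unique self-conjugate element $\mathfrak s_0$.

**Definition 1.1.** Let $\beta(x)=\frac12\{x\}(1-\{x\})$, where $\{x\}$ is the fractional part. For $\mathfrak s=[\kappa]\in\mathfrak S(D)$, the *Goeritz function* on $\Lambda_{\mathbb R}=\Lambda\otimes\mathbb R$ is
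$$f_\kappa(\theta)=\tfrac12\,G\big(\theta-\tfrac\kappa2\big)+\sum_{e=uw}\varepsilon_e\,\beta(\theta_u-\theta_w)-\tfrac\sigma8 .$$
The *lattice homology* of $(D,\mathfrak s)$ is the collection of groups
$$\mathbf H^i_t(D,\mathfrak s)=H_c^{\,i+\nu}\big(\{f_\kappa\le t\};\mathbb Z\big),$$
together with the restriction maps $\mathbf H^i_{t'}\to\mathbf H^i_t$ for $t'\ge t$.

Changing $\kappa$ within its class only translates $f_\kappa$. The groups jump only when $t$ crosses a fixed coset of $\mathbb Z$ (Lemma 3.1). Summing over this coset gives a bigraded $\mathbb Z[U]$-module, in which $U$ is restriction from $t$ to $t-1$.

**Definition 1.2.** Fix a field $\mathbb F$, and take the groups above with $\mathbb F$-coefficients. The *correction term* is
$$d(D,\mathfrak s)=2\inf\{\,t:\ \mathbf H^0_{t'}\to\mathbf H^0_t\text{ is nonzero for all }t'\ge t\,\}.$$

**Theorem 1.3 (Main result).**

1. *A sequence of Reidemeister moves induces an isometry of the groups $T$, a compatible bijection of the sets $\mathfrak S$ commuting with conjugation, and isomorphisms of the groups $\mathbf H^i_t$ commuting with restriction. This holds with any coefficients. Thus $\mathbf H(L,\mathfrak s)$ and $d(L,\mathfrak s)$ are link invariants.*
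2. *For knots, $d$ changes sign under mirroring and is additive under connected sum.*
3. *The number $\delta(K)=2d(K,\mathfrak s_0)$ defines a homomorphism from the smooth concordance group to $\mathbb Z$.*
4. *If $K$ is smoothly slice, there is a subgroup $M=M^\perp$ of $T$ such that $d(K,\mathfrak s_0+m)=0$ for all $m\in M$.*

**Theorem 1.4 (Comparisons).**

1. *If $G$ is positive definite of rank $n$, then $d(L,\mathfrak s)=\min_{\kappa\in\mathfrak s}\frac14(G(\kappa)-n)$.*
2. *For the link associated to a negative definite plumbing tree, $\mathbf H$ is Némethi's lattice cohomology of the tree, up to a shift of $t$.*
3. *The knots $T(3,7)$ and $P(-2,3,7)$ have the same double branched cover, but $\mathbf H$ distinguishes them.*

By (1) and the formula of Ozsváth–Szabó [OS2], our $d$ is the Heegaard Floer correction term of $\Sigma_2(L)$ for non-split alternating links. For alternating knots, $\delta$ is therefore the Manolescu–Owens invariant [MO]. By (2) and Zemke's theorem [Ze], $\mathbf H$ recovers Heegaard Floer homology over $\mathbb F_2$ in the plumbed case.

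**Theorem 1.5 (Diagonalization).**

1. *If the double cover of $S^4$ branched along a smooth closed connected surface has definite intersection form, then that form is diagonal.*
2. *If a smoothly slice knot has a diagram with positive definite Goeritz lattice of rank $n$, then this lattice embeds in $\mathbb Z^n$.*

**Remark 1.6.** The statements in Theorem 1.5 are known consequences of Donaldson's theorem [Do], and (2) is the obstruction behind Lisca's classification of slice two-bridge knots [Lis]. What is new is that they follow from Theorem 1.3 and a finite-dimensional minimax argument. Khovanov homology gives analysis-free proofs of other four-dimensional results, starting with [Ra]. We know of no earlier such proof of these two.

**Remark 1.7.** On lattice points, $f_\kappa$ is the weight function of [OS1, Ne]. The minimax formalism of §2 is an adaptation of Viterbo's [Vi] for generating functions. A second grading on the Floer homology of double branched covers was conjectured by Greene [Gr], and related symplectic constructions appear in [SS, Tw]. We do not use these.

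### 1.2. Outline of the paper

In §2 we study minimax values. In §3 we prove Reidemeister invariance. In §4 we derive the cobordism inequality and finish the proof of the main result. Theorem 1.5 is proved in §5, and Theorem 1.4 in §6, together with some examples. The last section, §7, is speculative and is not used elsewhere.

## 2. Minimax values of almost quadratic functions

In this section coefficients are in $\mathbb F$, and $H_c^*$ is Alexander–Spanier cohomology with compact supports.

Let $G$ be a symmetric bilinear form, possibly degenerate, on a finite-dimensional real vector space $E$. Put $p=b^+(G)$ and $\nu=\dim E-p$.

**Definition 2.1.** A function $f:E\to\mathbb R$ is *almost quadratic with form $G$* if it differs from $q(\theta)=\frac12G(\theta-z)$, for some $z\in E$, by a bounded Lipschitz function. We write $X_t=\{f\le t\}$.

Call a $p$-dimensional affine subspace a *positive plane* if $G$ is positive definite on its direction. On such a plane $f\to+\infty$. Hence a large ball in it defines a class
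$$u_t\in H_p(E,E\setminus X_t)\cong H^\nu_c(X_t).$$
The space of positive planes is connected, so $u_t$ is well defined up to sign. These classes are compatible with restriction. Moreover, $u_t=0$ exactly when large spheres in a positive plane bound in $\{f>t\}$. For $p=0$, this condition means that $\{f>t\}\neq\varnothing$.

Consider $q$ itself. If $T\geq0$, then $\{q\le T\}$ projects properly onto a $\nu$-dimensional plane, with balls as fibers. So $H^\nu_c(\{q\le T\})\cong\mathbb F$, generated by $u_T$. If $T<0$, then $u_T=0$. Since $f-q$ is bounded, the number
$$c(f)=\inf\{t:u_t\ne0\}$$
is finite.

**Lemma 2.2.** *We have $u_t\ne0$ if and only if $H^\nu_c(X_{t'})\to H^\nu_c(X_t)$ is nonzero for all $t'\ge t$. In particular, $d(D,[\kappa])=2c(f_\kappa)$.*

*Proof.* The class $u_t$ is the restriction of $u_{t'}$, which gives one implication. For large $t'$ there is a $T\ge0$ with $X_t\subset\{q\le T\}\subset X_{t'}$. The image of the restriction map then lies in $\mathbb Fu_t$, which gives the other. ∎

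**Proposition 2.3.** *Let $f$ and $g$ be almost quadratic, and write $(f\oplus g)(x,y)=f(x)+g(y)$.*

1. *$c(f\oplus g)\le c(f)+c(g)$.*
2. *Suppose $f\equiv a$ on a $p$-dimensional affine subspace whose direction meets $\ker G$ trivially. Then $c(f)\ge a$.*
3. *Let $H\subset E$ be a linear subspace such that $f|_H$ is almost quadratic, $H\cap\ker G=0$, and $\nu(G|_H)=b^-(G)$. Then $c(f|_H)+c(-f)\ge0$.*
4. *If $G$ is nondegenerate, then $c(-f)=-c(f)$. If both forms are nondegenerate, equality holds in (1).*

*Proof.* (1) Take $s>c(f)$ and $s'>c(g)$. The class $u_{s+s'}$ of $f\oplus g$ restricts on $\{f\le s\}\times\{g\le s'\}$ to $\pm u_s\times u_{s'}$. This is nonzero by the Künneth formula.

(2) Translate so that the subspace $I$ passes through $0$. The function $q$ is bounded on $I$, hence constant there. Since $I\cap\ker G=0$, there is a linear map $A:I\to E$ with $G(x,Ax)=|x|^2$. There is then a constant $C$ such that, for $x\in I$ and $\lambda\ge0$,
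$$f(x+\lambda Ax)-a\ \ge\ \lambda|x|^2-C\lambda^2|x|^2-C\lambda|x| .$$
Choose $\epsilon>0$ small. Then $\{x+\epsilon Ax\}$ is a positive plane, and the right side is nonnegative for $0\le\lambda\le\epsilon$ and $|x|$ large. Large spheres in this plane can therefore be moved into $I$ within $\{f\ge a\}$, and they bound balls in $I$. Hence $u_t=0$ for $t<a$.

(3) Consider $f|_H\oplus(-f)$ on $H\times E$. Its form has positive index
$$b^+(G|_H)+b^-(G)=\dim H.$$
The function vanishes on the diagonal copy of $H$, which meets the kernel trivially. Now apply (2) and (1).

(4) Taking $H=E$ in (3) gives $c(f)+c(-f)\ge0$. For the reverse inequality, let $t<c(f)$ and $s<c(-f)$. Then $\{f>t\}$ contains a locally finite cycle that differs from a positive plane by a compact cycle. Likewise, $\{f<-s\}$ contains a locally finite cycle that differs from a maximal negative plane by a compact cycle.

Compact cycles in $E$ are null-homologous, so these two cycles have intersection number $\pm1$. They must meet, and thus $t<-s$. This proves $c(-f)=-c(f)$. The last claim follows by applying (1) also to $-f$ and $-g$. ∎

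## 3. Goeritz functions and Reidemeister moves

The hyperplanes $\theta_u-\theta_w\in\mathbb Z$, for all pairs $u\ne w$ in $V$, cut $\Lambda_{\mathbb R}$ into simplices with vertex set $\Lambda$. Normalize one coordinate to be zero. Then this is the standard triangulation of the unit cubes, in which the simplices of a cube are the increasing chains of its vertices.

**Lemma 3.1.** *The function $f_\kappa$ is affine on each simplex, and its values on $\Lambda$ lie in $\frac18(G(\kappa)-\sigma)+\mathbb Z$. The set $X_t$ properly deformation retracts onto the full subcomplex $\Delta_t$ spanned by the lattice points with $f_\kappa\le t$.*

*Proof.* The function $\frac12x^2+\beta(x)$ is affine between consecutive integers, which gives the first claim. The second holds because $\beta$ vanishes on $\mathbb Z$ and $\kappa$ is characteristic.

Each simplex is the join of its face in $\Delta_t$ with the opposite face. Slide points of $X_t$ along the join lines towards the former. This does not increase $f_\kappa$. It preserves each simplex, so it is proper. ∎

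Thus $\mathbf H$ is the cohomology of the finitely supported simplicial cochains on the complexes $\Delta_t$. The next identity is the reason for our choice of $\beta$.

**Lemma 3.2 (Star–triangle identity).** *Let $a,b,c\in\mathbb R$, and put $y=x-a-b+c$. The function*
$$h(x)=\tfrac12y(y-1)+\beta(x-a)+\beta(x-b)-\beta(x-c)$$
*is non-increasing up to some point and non-decreasing after it. Its minimum is*
$$\beta(a-b)-\beta(a-c)-\beta(b-c).$$

*Proof.* By translating all the variables, assume $c=0$. Adding an integer to both $a$ and $x$, or to both $b$ and $x$, changes nothing. By symmetry, we may then assume $0\le a\le b<1$.

Since $\beta'(s)=\frac12-\{s\}$ away from the integers, we have almost everywhere
$$h'(x)=\lfloor x-a\rfloor+\lfloor x-b\rfloor-\lfloor x\rfloor .$$
On $(m,m+1)$ this lies between $m-2$ and $m$. So it is $\le0$ for $x<1$ and $\ge0$ for $x>2$. It equals $-1$ on $(1,1+a)$ and is $\ge0$ on $(1+a,2)$.

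The minimum is therefore attained at $x=1+a$. There $y=1-b$, and
$$h(1+a)=-\beta(b)+0+\beta(a-b)-\beta(a).\qquad∎$$

We use two standard consequences of the Leray spectral sequence with compact supports.

- **(A)** A proper surjection whose fibers are compact intervals or points induces an isomorphism on $H_c^*$.
- **(B)** Suppose $Z\subset X$ is closed, and $X\setminus Z$ maps to some space with all fibers having $H_c^*=0$. Then $H_c^*(X)\to H^*_c(Z)$ is an isomorphism.

A closed ray has $H^*_c=0$.

*Proof of Theorem 1.3(1).* We go through the effects of the Reidemeister moves on the Tait graph. Primes refer to the graph with fewer vertices or edges. In each case $\bar\Lambda$ changes at most by an orthogonal unimodular summand. This gives the required identifications of $T$ and $\mathfrak S$. The identifications are the same for the mirrored move.

*Loops and parallel edges.* An R1 move with a black monogon adds a loop. An R2 move with a black bigon adds two parallel edges of opposite signs. Neither changes $G$ or $f_\kappa$.

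*Stars.* An R3 move replaces a trivalent vertex $x$ by a triangle on its neighbors $a,b,c$, which need not be distinct. We use the names of vertices also for their coordinates.

Suppose first that the edges $xa,xb,xc$ have signs $+,+,-$. The edges $ab,ac,bc$ of the triangle then have signs $+,-,-$. With $y=x-a-b+c$,
$$(x-a)^2+(x-b)^2-(x-c)^2=y^2+(a-b)^2-(a-c)^2-(b-c)^2 .$$
So the coordinates $(\theta',y)$ give an orthogonal splitting $\Lambda=\Lambda'\oplus\langle1\rangle$, and $\sigma=\sigma'+1$, $\nu=\nu'$. Every class in $\mathfrak S$ has a representative $\kappa=(\kappa',1)$. Since $\frac12(y-\frac12)^2-\frac18=\frac12y(y-1)$, Lemma 3.2 gives
$$f_\kappa=f'_{\kappa'}+h-\min\nolimits_x h. \tag{3.1}$$
Forgetting $x$ is thus a proper surjection $X_t\to X'_t$ with interval fibers, and (A) applies.

If the signs are $-,-,+$, the same computation gives $\nu=\nu'+1$ and
$$f_\kappa=f'_{\kappa'}-(h-\min\nolimits_x h).$$
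The fiber of $X_t$ over a point of $X_t'$ is the whole line. Every other fiber is a union of two disjoint closed rays. By (B),
$$H_c^{j}(X_t)\cong H^{j}_c(X'_t\times\mathbb R)\cong H_c^{j-1}(X'_t).$$

*Pendant edges.* An R1 move with a white monogon adds a pendant edge $xa$. This is the case $b=c$ of the previous step, since parallel edges of opposite signs cancel and loops contribute nothing.

*Edges in series.* An R2 move with a white bigon involves a vertex $x$ with a positive edge $xa$ and a negative edge $xb$. The move deletes $x$ and identifies $a$ with $b$.

If $a$ and $b$ are the same vertex, then $f_\kappa$ is independent of $x$. So $X_t=X'_t\times\mathbb R$ and $\nu=\nu'+1$, as required.

Otherwise, let $e\in\Lambda$ be the basis vector at $x$. Then $G(e)=0$ and $G(e,\theta)=b-a$. Choose $\lambda\in\Lambda$ with $G(e,\lambda)=1$. The vectors $e,\lambda$ span a unimodular summand of signature zero, whose complement is isomorphic to $e^\perp/e=\Lambda'$. Hence $\sigma=\sigma'$ and $\nu=\nu'+1$.

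Modulo twice this summand, its characteristic vectors are multiples of $e$. We may therefore choose $\kappa$ orthogonal to $e$. Then
$$\frac{\partial f_\kappa}{\partial x}=\lfloor x-a\rfloor-\lfloor x-b\rfloor .$$
Where the coordinates satisfy $a\ne b$, the function $f_\kappa$ is monotone in $x$, and it changes by $b-a$ when $x$ increases by $1$. So the fibers of $X_t$ are closed rays there. On the hyperplane $a=b$, the function $f_\kappa$ is independent of $x$ and equals $f'_{\kappa'}$. By (B), $H_c^j(X_t)\cong H_c^{j-1}(X'_t)$.

In every case the shift in degree equals $\nu-\nu'$. All the isomorphisms commute with restriction in $t$, and hold with any coefficients. ∎

## 4. Band moves and the proof of the main result

Suppose $L'$ is obtained from $L$ by surgery along finitely many disjoint bands. Shrink the bands along their cores until each is a small flat rectangle lying across a single region of a diagram $D$ of $L$.

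We may assume that all of these regions are black. Indeed, pushing a finger of the link over a small disk containing one band reverses the colors in that disk. By further R2 moves away from the bands, we may also assume that the resulting diagram $D'$ of $L'$ is connected.

The black surface of $D'$ is that of $D$ cut along the cores of the bands. So both surfaces are connected. Each band merges the white regions at its two ends, and the crossings are unchanged. Therefore:

> $\Lambda'\subset\Lambda$ is defined by one equation $\theta_u=\theta_w$ for each band. Both $G$ and the sum of the $\beta$-terms restrict to the corresponding objects for $D'$.

Mirroring a diagram reverses every $\varepsilon_e$, and so replaces $f_\kappa$ by $-f_\kappa$. Writing $\bar L$ for the mirror of $L$, Proposition 2.3(3) gives the following.

**Proposition 4.1 (Cobordism inequality).** *Suppose $\Lambda'\cap\ker G=0$ and $\nu(G')=b^-(G)$. If $f_\kappa|_{\Lambda'_{\mathbb R}}=f'_{\kappa'}+a$ for a constant $a$, then*
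$$d(L',[\kappa'])+d(\bar L,[\kappa])+2a\ \ge\ 0 .$$

*Proof of Theorem 1.3(2).* The Goeritz form of a knot is nondegenerate. For the standard diagram of a connected sum, the Goeritz function is $f_{\kappa_1}\oplus f_{\kappa_2}$. Both assertions now follow from Proposition 2.3(4). ∎

Write $K_1\ge K_0$ if the knot $K_1$ is obtained from the split union of the knot $K_0$ with an $n$-component unlink by $n$ band moves.

**Proposition 4.2.** *If $K_1\ge K_0$, there is an isotropic subgroup $N\subset T(K_1)$ and an isometry $N^\perp/N\cong T(K_0)$ such that*
$$d(K_1,\mathfrak s_0+y)=d(K_0,\mathfrak s_0+[y])\qquad\text{for all }y\in N^\perp .$$

*Proof.* Let $L$ be the split union, let $L'=K_1$, and choose diagrams as above. The form $G$ presents $H_1(\Sigma_2(L))$, so its kernel has rank $n$. The sublattice $\Lambda'$ is nondegenerate and has corank at most $n$. Therefore
$$\Lambda_{\mathbb Q}=\Lambda'_{\mathbb Q}\oplus(\ker G)_{\mathbb Q}.$$
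So $\bar\Lambda$ is an overlattice of $\Lambda'$. Its index is odd, because $\det G'$ is odd. Put $N=\bar\Lambda/\Lambda'$. Then $N^\perp=\bar\Lambda^*/\Lambda'$ and $N^\perp/N=T(D)$.

The link $L$ also has a diagram with the same Tait graph as a diagram of $K_0$: draw the unlink as small circles in the unbounded region. By Theorem 1.3(1), we obtain identifications $T(D)\cong T(K_0)$ and $\mathfrak S(D)\cong\mathfrak S(K_0)$ under which
$$d(L,\cdot)=d(K_0,\cdot),\qquad d(\bar L,\cdot)=d(\bar K_0,\cdot)=-d(K_0,\cdot).$$

Every characteristic vector $\kappa$ of $\bar\Lambda$ is also characteristic for $\Lambda'$, and $f_\kappa$ restricts to $f'_\kappa$. Proposition 4.1 gives $d(K_1,[\kappa])\ge d(K_0,[\kappa])$. The same argument for the mirrors gives the reverse inequality.

Finally, represent $\mathfrak s_0$ by a characteristic vector $\kappa_0\in\Lambda'$. It is still characteristic for $\bar\Lambda$, since the index is odd, so it represents $\mathfrak s_0$ for $K_0$ too. The characteristic vectors of $\bar\Lambda$ are then $\kappa_0+2\bar\Lambda^*$, which proves the formula. ∎

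*Proof of Theorem 1.3(3) and (4).* Put a concordance from $K_0$ to $K_1$ in normal form [KSS], with minima first, then fusion bands, then fission bands, then maxima. The middle level is a knot $K_2$ with $K_2\ge K_0$ and $K_2\ge K_1$. By Proposition 4.2, $\delta(K_0)=\delta(K_2)=\delta(K_1)$. Additivity was proved in (2).

By Lemma 3.1, $\delta\in\frac12(G(\kappa_0)-\sigma)+4\mathbb Z$. This is an integer: as $\det G$ is odd, both $G(\kappa_0)$ and $\sigma$ have the parity of $\operatorname{rk}\Lambda$. This proves (3).

For (4), take $K_0=K$ and let $K_1$ be the unknot, for which $T=0$ and $d=0$. Applying Proposition 4.2 to $K_2\ge K_1$ gives $M_2=M_2^\perp\subset T(K_2)$, with $d=0$ on $\mathfrak s_0+M_2$. Applying it to $K_2\ge K$ gives a subgroup $N$. Put
$$M=\big((M_2\cap N^\perp)+N\big)/N\ \subset\ N^\perp/N\cong T(K).$$
Then $d=0$ on $\mathfrak s_0+M$. Also $M=M^\perp$, because $(M_2+N)\cap N^\perp=(M_2\cap N^\perp)+N$. ∎

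## 5. Diagonalization

If $G$ is positive definite, then $\nu=0$, and $u_t$ is nonzero exactly when $X_t$ is nonempty. So $c(f_\kappa)=\min f_\kappa$, and the minimum is attained on $\Lambda$ by Lemma 3.1. This proves Theorem 1.4(1).

We use Elkies's theorem [El]: *a positive definite unimodular lattice of rank $n$, all of whose characteristic vectors have square at least $n$, is isomorphic to $\mathbb Z^n$.*

*Proof of Theorem 1.5(2).* Let $M$ be as in Theorem 1.3(4), and let $\Lambda_M\subset\Lambda^*$ be its preimage. This is a unimodular overlattice of odd index. Its characteristic vectors are $\kappa_0+2\Lambda_M$, which are exactly the representatives of the classes in $\mathfrak s_0+M$. By Theorem 1.4(1), they all have square at least $n$. Hence $\Lambda_M\cong\mathbb Z^n$. ∎

*Proof of Theorem 1.5(1).* Let $X$ be the double cover, branched along $F$. After mirroring, assume that its intersection form $Q$ is positive definite, of rank $n$. Since $F$ is connected, $b_1(X)=0$ (see [Ma]).

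By [KSS], we may assume that $F$ consists of a band cobordism between unlinks $L'$ and $L$, capped at both ends by trivial disks. Accordingly,
$$X=H'\cup W\cup H,$$
where $W$ covers the band cobordism and $H',H$ are 1-handlebodies. Choose $D$ and $D'$ as in §4. The black surface of $D$ is that of $D'$ together with the bands, so $X_D=X_{D'}\cup W$. The induced map on $H_2$ is the inclusion $\Lambda'\subset\Lambda$. Put
$$Z=W\cup H,\qquad Y=X_{D'}\cup Z=X_D\cup H .$$
Then $Y$ is closed and has intersection lattice $\bar\Lambda$, while $X=H'\cup Z$.

*Step 1: $\Lambda'$ injects into $\bar\Lambda$.* An element $y$ of the kernel lies in $\ker G'$. Since $H_1(X_{D'})=0$, inclusion identifies $H_2(\partial X_{D'})$ with $\ker G'$. The Mayer–Vietoris sequence of $Y$ then shows that $y$ vanishes in $H_2(Z)$. It also vanishes in $H_2(H')=0$. By the Mayer–Vietoris sequence of $X$, it comes from $H_3(X)=0$. So $y=0$.

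*Step 2: $Q$ is the orthogonal complement of $\Lambda'$ in $\bar\Lambda$, modulo its radical.* The manifold $X$ is obtained from $Z$ by adding 3- and 4-handles, so $Q$ is $H_2(Z)$ modulo its radical. The image of $H_2(Z)$ in $H_2(Y)$ is the kernel of
$$H_2(Y)\to H_2(X_{D'},\partial X_{D'})\cong\operatorname{Hom}(\Lambda',\mathbb Z).$$
This kernel is the orthogonal complement of $\Lambda'$.

*Step 3: splitting the lattice.* As $L'$ is an unlink, $\Lambda'=A\oplus\ker G'$ with $A$ unimodular. Let $I$ be the saturation of $\ker G'$ in $\bar\Lambda$. It is a primitive isotropic sublattice of the unimodular lattice $A^\perp$. Adjoining a dual basis to $I$ gives a unimodular lattice $J$ of signature zero and rank $2\operatorname{rk}I$. By Step 2, we get an orthogonal decomposition
$$\bar\Lambda=A\oplus J\oplus Q .$$
It follows that $\sigma=\sigma'+n$ and $b^-(G)=b^-(A)+\operatorname{rk}I=\nu(G')$.

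The lattice $J$ has a characteristic vector $\kappa_I\in I$, because the linear function $G(j)\bmod2$ on $J$ vanishes on $I$. Choose a characteristic vector $\kappa_A$ of $A$. For any characteristic vector $\xi$ of $Q$, put $\kappa=\kappa_A+\kappa_I+\xi$. Then
$$f_\kappa|_{\Lambda'_{\mathbb R}}=f'_{\kappa_A}+\tfrac18\big(Q(\xi)-n\big).$$
Both $L'$ and $\bar L$ are unlinks, so their correction terms vanish by Theorem 1.3(1). Proposition 4.1 gives $Q(\xi)\ge n$, and Elkies's theorem gives $Q\cong\mathbb Z^n$. ∎

## 6. Examples

### 6.1. Plumbing trees

Let $\Gamma$ be a negative definite plumbing tree with weights $-m_v$. Make all its edges positive. Add a vertex $\infty$, joined to each $v$ by $|m_v-\deg v|$ edges having the sign of $m_v-\deg v$. This planar signed graph is the Tait graph of the link associated to $\Gamma$. With $\theta_\infty=0$, the form $G$ is minus the plumbing form.

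On $\Lambda=\mathbb Z^\Gamma$, the function $f=f_\kappa$ is Némethi's weight function up to a constant. His lattice cohomology is $\bigoplus_tH^*(S_t)$, where $S_t$ is the union of the unit cubes, of any dimension, all of whose vertices have $f\le t$.

*Proof of Theorem 1.4(2).* We show that $S_t\hookrightarrow\Delta_t$ is a homotopy equivalence. Both are finite complexes.

Build $\Delta_t$ from $S_t$ by going through the cubes not in $S_t$ in order of increasing dimension. For each, add the simplices of $\Delta_t$ interior to that cube. Index the vertices of such a cube by the subsets of a set $C\subset\Gamma$.

The interior simplices are the chains containing both $\varnothing$ and $C$. There are none in $\Delta_t$ unless $f(\varnothing),f(C)\le t$. In that case $|C|\ge2$, and we attach the join of the main diagonal with the order complex of the poset
$$P=\{\varnothing\ne S\subsetneq C: f(S)\le t\}.$$
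It is attached along the join of $P$ with the two endpoints of the diagonal. It therefore suffices to show that $P$ is contractible, which we do by induction on $|C|$.

Choose $\ell\in C$ with at most one neighbor in $C$. As $S$ varies over subsets of $C\setminus\ell$, the difference $f(S\cup\ell)-f(S)$ takes at most two values, which are consecutive integers. So it is always $\le0$ or always $\ge0$. After replacing subsets by their complements if necessary, assume it is always $\le0$.

The poset $P\setminus\{C\setminus\ell\}$ is then contractible, by the comparisons $S\subset S\cup\ell\supset\{\ell\}$. If $C\setminus\ell\notin P$, we are done. Otherwise, $P$ is obtained from this poset by coning off the analogous poset for the facet $C\setminus\ell$. That facet has a vertex with $f>t$, since the cube does and removing $\ell$ never decreases $f$. So its poset is contractible by induction, and hence so is $P$. ∎

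### 6.2. Topologically slice pretzel knots

Let $p<q,r$ be positive odd integers with $qr<p(q+r)$. Up to mirroring, the pretzel knot $P(-p,q,r)$ has a diagram with three white regions and
$$G(\theta)=q\theta_1^2+r\theta_2^2-p(\theta_1-\theta_2)^2 .$$
This form is even and indefinite. So we may take $\kappa_0=0$, and $f=\frac12G$ on $\mathbb Z^2$.

The $\theta_1$-axis is a positive plane. Its two ends are joined by the edge path
$$\dots,(2,0),(1,0),(1,1),(0,1),(-1,0),(-2,0),\dots$$
Along this path $f\ge\frac12\min(q-p,\,r-p)$. Hence
$$\delta\ge2\min(q-p,\,r-p)>0,$$
and the knot has infinite order in the smooth concordance group.

This applies to $P(-3,5,7)$, which has trivial Alexander polynomial and is therefore topologically slice [FQ]. Its failure to be smoothly slice, classically proved by gauge theory (see [Ru]), is thus visible in four values of a binary quadratic form.

### 6.3. Two involutions on one manifold

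Both $T(3,7)$ and $P(-2,3,7)$ have double branched cover $\Sigma(2,3,7)$. Both have determinant one, so $\mathfrak S$ is a single point.

*Proof of Theorem 1.4(3).* For one chirality of $T(3,7)$, the Tait graph of the closed braid $(\sigma_1\sigma_2)^7$ is a wheel with seven positive rim edges and seven negative spokes. Normalizing the hub coordinate to zero,
$$G(\theta)=\sum_{i\in\mathbb Z/7}(\theta_i-\theta_{i+1})^2-\sum_i\theta_i^2 .$$
The eigenvalues are $1-2\cos(2\pi j/7)$, so $\nu=3$ and $\sigma=1$. The vector $\mathbf 1=(1,\dots,1)$ is characteristic. For $\kappa=\mathbf 1$ and $k\in\mathbb Z^7$,
$$f(k)=\tfrac12\Big(G(k)+\sum_ik_i\Big)-1 .$$

In particular, $f(m\mathbf 1)=-\frac72m(m-1)-1\le-1$, so the line $\mathbb R\mathbf 1$ lies in $\Delta_{-1}$. On the other hand, $f\ge0$ at the indicator vector of every nonempty proper subset of $\mathbb Z/7$. The edge from $0$ to $\mathbf 1$ is therefore a maximal simplex of $\Delta_{-1}$. Its dual cochain is a cocycle, and it evaluates to $\pm1$ on the locally finite cycle $\mathbb R\mathbf 1$. Thus $H^1_c(\Delta_{-1})\neq0$, that is,
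$$\mathbf H^{-2}_{-1}(T(3,7))\ne0 .$$

One chirality of $P(-2,3,7)$ has the positive definite form $G=\theta_1^2+4\theta_1\theta_2+5\theta_2^2$. For it, $\mathbf H^i=0$ for all $i<0$.

For the other chirality $\nu=2$, so $\mathbf H^{-2}_t=H_c^0(\Delta_t)$. The Goeritz function is now concave along lattice lines parallel to the $\theta_1$-axis. So every vertex of $\Delta_t$ lies on a ray contained in $\Delta_t$. There are no compact components, and $\mathbf H^{-2}=0$ again. ∎

## 7. The relation to real Floer homology

Nothing in this section is proved here, and nothing above depends on it.

Section 6.3 shows that $\mathbf H$ depends on the covering involution, as the real Floer theories do. For Montesinos knots, the real Seiberg–Witten computations of [KPT] are governed by lattice cohomology with the weight $t$ contributing one degree rather than two. This suggests considering the groups
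$$\widehat{\mathbf H}{}^i_t=H_c^{i+\nu}(X_t\setminus X_{t-1}),$$
with the single grading $t-i$.

**Question 7.1.** Let $K$ be a knot. Is there a spectral sequence from $\widehat{\mathbf H}(K,\mathfrak s)$, graded in this way, to the integral real Heegaard Floer homology $\widehat{HFR}(\Sigma_2(K),\mathfrak s)$ of [Bo]?

**Question 7.2.** Does $d(K,\mathfrak s)$ equal the Heegaard Floer correction term of $\Sigma_2(K)$ for every knot?

A positive answer to Question 7.2 would give a formula for these correction terms in terms of a Goeritz matrix. A negative answer at $\mathfrak s_0$ would show that $\delta$ is a concordance homomorphism different from that of [MO].

Finally, the band moves of §4 induce restriction maps on sublevel cohomology. It would be interesting to make these maps functorial, with signs adapted to the grading $t-i$, and to look for Miyazawa's invariant of surfaces in the resulting theory.

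## References

[Bo] C. M. Bonciocat, *Real Heegaard Floer homology with integral coefficients*, arXiv:2608.15027.

[DSS] I. Dai, H. Sasahira, M. Stoffregen, *Lattice homology and Seiberg–Witten–Floer spectra*, preprint (2023).

[Do] S. K. Donaldson, *The orientation of Yang–Mills moduli spaces and 4-manifold topology*, J. Differential Geom. 26 (1987).

[El] N. Elkies, *A characterization of the $\mathbb Z^n$ lattice*, Math. Res. Lett. 2 (1995).

[FQ] M. Freedman, F. Quinn, *Topology of 4-manifolds*, Princeton University Press, 1990.

[GL] C. McA. Gordon, R. A. Litherland, *On the signature of a link*, Invent. Math. 47 (1978).

[Gr] J. Greene, *A spanning tree model for the Heegaard Floer homology of a branched double-cover*, J. Topol. 6 (2013).

[GM] G. Guth, C. Manolescu, *Real Heegaard Floer homology*, arXiv:2504.09034.

[KPT] S. Kang, J. Park, M. Taniguchi, *Cables of the figure-eight knot via real Frøyshov invariants*, preprint (2024).

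[KSS] A. Kawauchi, T. Shibuya, S. Suzuki, *Descriptions on surfaces in four-space, I: Normal forms*, Math. Sem. Notes Kobe Univ. 10 (1982).

[Li1] J. Li, *Monopole Floer homology and real structures*, preprint (2022).

[Li2] J. Li, *Real monopole Floer homology and the Alexander polynomial*, arXiv:2611.14806.

[Lis] P. Lisca, *Lens spaces, rational balls and the ribbon conjecture*, Geom. Topol. 11 (2007).

[MO] C. Manolescu, B. Owens, *A concordance invariant from the Floer homology of double branched covers*, Int. Math. Res. Not. (2007).

[Ma] W. S. Massey, *Proof of a conjecture of Whitney*, Pacific J. Math. 31 (1969).

[Mi] J. Miyazawa, *A gauge theoretic invariant of embedded surfaces in 4-manifolds and exotic $P^2$-knots*, arXiv:2312.02041.

[Ne] A. Némethi, *Lattice cohomology of normal surface singularities*, Publ. RIMS 44 (2008).

[OS1] P. Ozsváth, Z. Szabó, *On the Floer homology of plumbed three-manifolds*, Geom. Topol. 7 (2003).

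[OS2] P. Ozsváth, Z. Szabó, *On the Heegaard Floer homology of branched double-covers*, Adv. Math. 194 (2005).

[Ra] J. Rasmussen, *Khovanov homology and the slice genus*, Invent. Math. 182 (2010).

[Ru] L. Rudolph, *Quasipositivity as an obstruction to sliceness*, Bull. Amer. Math. Soc. 29 (1993).

[SS] P. Seidel, I. Smith, *Localization for involutions in Floer cohomology*, Geom. Funct. Anal. 20 (2010).

[Sr] E. Srivastava, *Absolute $\mathbb Z/2$ gradings in real Heegaard Floer homology*, arXiv:2602.21385.

[Tw] E. Tweedy, *On the anti-diagonal filtration for the Heegaard Floer chain complex of a branched double-cover*, J. Symplectic Geom. 12 (2014).

[Vi] C. Viterbo, *Symplectic topology as the geometry of generating functions*, Math. Ann. 292 (1992).

[Ze] I. Zemke, *The equivalence of lattice and Heegaard Floer homology*, Duke Math. J. 174 (2025).
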